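\documentclass[aps,pre,twocolumn,groupedaddress]{revtex4}

\usepackage{amsmath,amssymb}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\kk}{\vec{\bf k}}

\begin{document}

\title{How Much Order a Finite Susceptibility Allows:\\
An Exact Inequality for the 3D Random Field $XY$ Model}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We have derived an upper bound on the magnetic structure factor of the
3D random field $XY$ model in terms of its magnetic susceptibility.  On an
$L \times L \times L$ simple cubic lattice with periodic boundary
conditions, the disconnected part of $S(\kk)$ is at most
$C L (\ln L)^6 [1 + \max \chi(\kk)]$, where $C$ is an absolute constant.
This holds at every temperature and for every isotropic distribution of
independent random fields, including fields of fixed length.  It gives the
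exponent inequality $\bar\eta \ge \eta + 1$, which runs opposite to that of
Schwartz and Soffer.  If $\chi(\kk)$ is bounded, the magnetization per spin
must vanish at least as fast as $L^{-1}$, up to logarithms, and the predicted
Bragg glass is excluded along with the ferromagnet.  An equilibrium
magnetization of order $L^{-3/4}$, the scaling suggested by Monte Carlo work,
would force the susceptibility to grow at least like $L^{1/2}$, again up to
logarithms.  The proof rests on a second result: a smooth twist of a region
of size $\ell$ changes the free energy by no more than $\ell$ times a power
of $\ln \ell$, with exponential tails, at every length scale and with
vortices allowed.
\end{abstract}

\maketitle

\section{Introduction}

It is still not known what kind of order, if any, the three-dimensional (3D)
random-field $XY$ model (RFXYM) has at low temperature.  The arguments of
Larkin\cite{Lar70} and of Imry and Ma\cite{IM75} say that an arbitrarily weak
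random field destroys ferromagnetism.  Elastic theory\cite{GL95} predicts
that a Bragg glass takes its place, with spin correlations which decay as
$r^{-\mu}$ and $\mu$ between 1 and about 1.1.  There is
numerical\cite{GH96} and heuristic\cite{Fis97} support for the stability of
this phase against vortices.

A different picture was proposed by Fisch,\cite{Fis18} who simulated lattices
with $L \le 128$ at a field strength $h_r = 1.875$ and temperature
$T = 1.00$.  He found that the magnetizations per spin of cooled and warmed
samples differ by roughly $L^{-3/4}$, that the structure factor $S(k)$ grows
about logarithmically as $k \to 0$, and that the susceptibility at
$\kk = 0$ levels off near 14.2.  He took the last observation as evidence
against a ferromagnetic phase, and later reported qualitatively similar
behavior at $h_r = 1.5$.\cite{Fis19}

To draw such a conclusion one must know how much order is compatible with a
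given susceptibility.  The thermal identity $S = T\chi$ fails in a random
field, because $S$ also contains a frozen, or disconnected, part.  For
Gaussian fields, Schwartz and Soffer\cite{SS85} bounded this part from
{\it below} by a multiple of $\chi^2$.  In terms of the usual exponents their
result is $\bar\eta \le 2\eta$.  It has been extended and applied in several
directions,\cite{VS95,Fel01,IS20} and renormalization group work indicates
that it is not in general an equality.\cite{TBT13}  We know of no rigorous
bound in the opposite direction which uses only the averaged susceptibility.

Here we prove such a bound.  It applies to the Hamiltonian of
Ref.~\onlinecite{Fis18} at all temperatures, field strengths and sizes.  It
turns the inference from a finite susceptibility into a quantitative theorem.
It also shows that a bounded susceptibility and an $L^{-3/4}$ magnetization
cannot both be asymptotic properties of the equilibrium state.  No simulations
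were done for this work.

\section{The Model}

We use a periodic $L \times L \times L$ simple cubic lattice, $L \ge 4$, and
measure energies in units of the exchange constant:
\begin{equation}
 H = - \sum_{\langle x x' \rangle} \cos(\phi_x - \phi_{x'})
     - \sum_x h_x \cos(\phi_x - \theta_x) \, .
\end{equation}
The quenched angles $\theta_x$ are independent and uniform on the circle.  The
amplitudes $h_x \ge 0$ are independent and identically distributed, and
independent of the angles.  The {\it fixed-length} model of
Ref.~\onlinecite{Fis18} has $h_x = h_r$.  In the {\it Gaussian} model the two
Cartesian components of the field are independent centered Gaussians of
variance $h_r^2$.

Angle brackets denote the Gibbs average at $T = 1/\beta > 0$, and
$\Var\, A = \langle |A - \langle A \rangle|^2 \rangle$ is the thermal
variance.  The average over the fields is $\E$, and
$\|A\|_p = (\E |A|^p)^{1/p}$.  For a bond $b$, $\nabla_b \psi$ is the
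difference of $\psi$ across $b$, and
$\|\nabla\psi\|^2 = \sum_b (\nabla_b \psi)^2$.  The letter $C$ stands for
absolute constants, which may change from line to line.

In the variables $u_x = \phi_x - \theta_x$, the quenched angles appear only in
the exchange term:
\begin{equation}
 H = - \sum_b \cos(\nabla_b u + \nabla_b \theta) - \sum_x h_x \cos u_x \, .
 \label{Hu}
\end{equation}
Thus replacing $\theta$ by $\theta + \psi$ is the same as imposing the twist
$\nabla \psi$ on the bonds.  Let $F(\theta) = -T \ln Z$, and define
\begin{equation}
 I(\psi) = \sum_b \sin(\nabla_b \phi)\, \nabla_b \psi \, , \qquad
 \tau_\theta(\psi) = \langle I(\psi) \rangle_\theta \, .
\end{equation}
The torque $\tau(\psi)$ is linear in $\psi$.  Differentiating
$F(\theta + t\psi)$ gives $dF/dt = \tau_{\theta + t\psi}(\psi)$ and
\begin{equation}
 \frac{d^2 F}{dt^2} = \sum_b \langle \cos \nabla_b \phi \rangle
 (\nabla_b \psi)^2 - \beta\, \Var\, I(\psi) \le \|\nabla\psi\|^2 .
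 \label{F2}
\end{equation}
We will use two more facts.  First, $F$ has period $2\pi$ in each $\theta_x$.
Second, if $\psi$ does not depend on the fields, then $\theta + \psi$ has the
same distribution as $\theta$.  This is a form of statistical tilt
symmetry.\cite{SVBO88}  Integrating $dF/dt$, it gives
\begin{equation}
 \| F(\theta + \psi) - F(\theta) \|_p \le \| \tau(\psi) \|_p \, .
 \label{Ftau}
\end{equation}

Imry and Ma assumed that a twist on a scale $\ell$ involves an energy of order
$\ell^{d-2}$, and Ref.~\onlinecite{Fis18} doubts that this remains true beyond
the Imry-Ma length.  Equation~(\ref{F2}) does not settle the matter, since it
gives no bound on the term linear in the twist.  Aizenman and Wehr\cite{AW90}
got around this by combining opposite twists.  Dario, Harel and
Peled\cite{DHP} made their argument quantitative for Gaussian fields.  In 3D
they bounded the spatially averaged magnetization by an inverse power of $L$,
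uniformly in the boundary condition.  The use of slow rotations together with
convexity comes from these papers, and a related use of shift invariance is
made for random surfaces in Ref.~\onlinecite{DEHP}.  We will need to bound the
linear term itself.

\section{Structure factor and magnetic susceptibility}

Write the spins as complex numbers, $s_x = e^{i\phi_x}$.  For a complex
function $f$ on the lattice, let $s(f) = \sum_x f_x s_x$ and
$\|f\|^2 = \sum_x |f_x|^2$.  We define two nonnegative quadratic forms,
\begin{equation}
 D[f] = \E\, |\langle s(f) \rangle|^2 , \qquad
 X[f] = \beta\, \E\, \Var\, s(f) \, .
\end{equation}
By translation invariance, both are diagonal in plane waves.  Their values at
$f_x = L^{-3/2} e^{i \kk \cdot x}$ are the disconnected structure factor
$D(\kk)$ and the susceptibility $\chi(\kk)$, and
\begin{equation}
 S(\kk) = D(\kk) + T \chi(\kk) \, .
\end{equation}
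These $S$ and $\chi$ are the sample averages of the quantities defined in
Ref.~\onlinecite{Fis18}.  The magnetization per spin,
$M = L^{-3} \sum_x s_x$, obeys $\E \langle |M|^2 \rangle = S(0)/L^3$.

It is useful to look at one length scale at a time.  For an integer
$1 \le \ell \le L$, let $D_\ell$ and $\chi_\ell$ be the maxima of $D[f]$ and
$X[f]$ over all $f$ with $\|f\| = 1$ which vanish outside some cube of side
$\ell$.  Both are nondecreasing in $\ell$, and $D_\ell \le \ell^3$.  At the
largest scale,
\begin{equation}
 D_L = \max_{\kk} D(\kk) \, , \qquad \chi_L = \max_{\kk} \chi(\kk) \, .
\end{equation}
Where there is power-law scaling, the exponents are defined by
\begin{equation}
 D_\ell = \ell^{\,4 - \bar\eta + o(1)} , \qquad
 \chi_\ell = \ell^{\,2 - \eta + o(1)} .
 \label{exps}
\end{equation}
This corresponds to $D(k) \sim k^{-4 + \bar\eta}$ and
$\chi(k) \sim k^{-2 + \eta}$.  A bounded susceptibility has $\eta = 2$.

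\section{Analytical results for $S(\kk)$ and $\chi(\kk)$}

Throughout, $\lambda = 1 + \ln \ell$.  Our main result is the following.

\medskip\noindent
{\bf Theorem 1.}  {\it For every $T > 0$, every distribution of the amplitudes
$h_x$, and all $1 \le \ell \le L$,}
\begin{equation}
 D_\ell \le C\, \ell\, \lambda^6\, (1 + \chi_\ell) \, .
 \label{main}
\end{equation}

To state the twist estimate, let $\mathcal{T}_\ell$ be the set of real
functions $\psi$ on $\mathbb{Z}^3$ which vanish outside a cube of side $\ell$
and have $|\nabla_b \psi| \le 1/\ell$ on every bond.  A finitely supported
function on $\mathbb{Z}^3$ is placed on the periodic lattice by adding up its
periodic images.  This operation is linear, and takes integer functions to
integer functions.

\medskip\noindent
{\bf Theorem 2.}  {\it Under the same conditions, for all
$\psi \in \mathcal{T}_\ell$ and $p \ge 2$,}
\begin{equation}
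 \| F(\theta + \psi) - F(\theta) \|_p \le \| \tau(\psi) \|_p
 \le C\, p\, \ell\, \lambda^5 .
 \label{twist}
\end{equation}

By Markov's inequality with $p = z \ge 2$, the change in free energy exceeds
$e C z \ell \lambda^5$ with probability at most $e^{-z}$.  For comparison, the
usual concentration estimate for $\ell^3$ independent fields gives only
$\ell^{3/2}$.  We prove Theorem~2 first, then Theorem~1, and then give the
consequences.

\medskip\noindent
{\it Proof of Theorem 2.}  The idea is that a twist through many full turns
can be reduced modulo $2\pi$.  What remains has structure only on shorter
scales.  By making the reduction at random, we can give that structure
independent signs.

If $\psi \in \mathcal{T}_\ell$, at most $3\ell^2(\ell + 1)$ bonds have
$\nabla_b \psi \ne 0$, and at most two of them fall on the same bond of the
periodic lattice.  Therefore
\begin{equation}
 |\tau(\psi)| \le 6 \ell^2 , \qquad \|\nabla \psi\|^2 \le 12 \ell \, .
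 \label{crude}
\end{equation}
Fix $p$ and $\ell_0 \le L$.  In this proof $\lambda = 1 + \ln \ell_0$.  Let
$a$ be the smallest number such that $\|\tau(\psi)\|_p \le a \ell$ for all
$\ell \le \ell_0$ and $\psi \in \mathcal{T}_\ell$.  It is finite by
Eqn.~(\ref{crude}).  Put $\gamma = \kappa p \lambda^5$, where $\kappa \ge 3$
is an absolute constant to be chosen.  We will show that
$a \le 24 \pi \gamma$.

For $\ell < \gamma$, Eqn.~(\ref{crude}) gives
$\|\tau(\psi)\|_p \le 6 \gamma \ell$.  So take $\gamma \le \ell \le \ell_0$
and $\psi \in \mathcal{T}_\ell$, and let $y = \gamma \psi$.  Choose
$w = 2^m$, $m \ge 0$, with $\ell/(2\gamma) < w \le \ell/\gamma$.  Then
$|\nabla_b y| \le 1/w$, $3w \le \ell$ and $m + 1 \le 2\lambda$.  We claim
that there is a finitely supported integer function $\nu$, independent of the
fields, such that
\begin{equation}
 \| \tau(y - \nu) \|_p \le C_1 (p \gamma)^{1/2} \lambda^{5/2}\, a \ell \, ,
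 \label{round}
\end{equation}
where $C_1$ is an absolute constant which does not depend on $\kappa$.

Suppose this is so, and let $F_\pm = F(\theta \pm 2\pi y) - F(\theta)$.  By
periodicity we may replace $y$ by $y - \nu$ in $F_\pm$, so Eqn.~(\ref{Ftau})
gives $\|F_\pm\|_p \le 2\pi \|\tau(y - \nu)\|_p$.  By Eqn.~(\ref{F2}),
$F_\pm \le \pm 2\pi \tau(y) + 2\pi^2 \|\nabla y\|^2$.  Using both signs,
\begin{equation}
 2\pi |\tau(y)| \le |F_+| + |F_-| + 24 \pi^2 \gamma^2 \ell \, .
\end{equation}
Dividing by $2\pi\gamma$ and inserting Eqn.~(\ref{round}), we find
\begin{equation}
 \|\tau(\psi)\|_p \le
 \left( 2 C_1 \kappa^{-1/2} a + 12 \pi \gamma \right) \ell \, .
\end{equation}
With $\kappa \ge 16 C_1^2$, the two cases together give
$a \le a/2 + 12\pi\gamma$, which is the theorem.

It remains to construct $\nu$.  We use a version of randomized
rounding\cite{RT87} with many scales.  For $j = 0, \ldots, m$, let
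$\delta_j = 2^{-j}$ and $\ell_j = \delta_j w$.  Tile $\mathbb{Z}^3$ with cubes
of side $\ell_j$, called the cubes of level $j$.  For such a cube $Q$, let
$Q^*$ be the union of $Q$ and its 26 neighbors, and let
\begin{equation}
 b_Q(x) = \max \{ 0,\, 1 - \dist(x, Q)/\ell_j \} \, ,
\end{equation}
with distance measured in the maximum norm.  This function is 1 on $Q$ and 0
outside $Q^*$.  The functions $\rho_Q = b_Q / \sum_{Q'} b_{Q'}$, where the sum
is over level $j$, form a partition of unity with
$|\nabla_b \rho_Q| \le C/\ell_j$.

Give every cube of every level an independent auxiliary variable $U_Q$,
uniform on $[0,1]$.  The average over these is written $\E_U$.  With
$\Gamma(z) = 2\, \dist(z, \mathbb{Z})$, define for $0 \le j \le m + 1$
\begin{align}
 Y_j(x) &= \sum_{j' < j} \delta_{j'}
   \sum_{Q \text{ of level } j'} U_Q\, b_Q(x) \, , \\
 v_j(x) &= y(x) + \Gamma(Y_j(x)) \, ,
\end{align}
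and let $\nu(x) = \lfloor v_{m+1}(x) \rfloor$.

For $j \ge 1$, $Y_j(x)$ contains one level 0 variable with coefficient one.
Hence $\Gamma(Y_j(x))$ is uniform on $[0,1]$.  It follows that
$\E_U \nu = y$, that $\nu$ equals $\lfloor y \rfloor$ or
$\lfloor y \rfloor + 1$, and that almost surely $\nu = 0$ wherever $y = 0$.
Each level adds at most $C \delta_j / \ell_j = C/w$ to the gradient, and at
most 27 of its functions $b_Q$ are nonzero at any site.  So
\begin{equation}
 |\nabla_b v_j| \le \epsilon \equiv \frac{C (m+1)}{w} \, , \qquad
 |v_{m+1} - v_j| \le 108\, \delta_j \, .
 \label{vj}
\end{equation}
Note that $\epsilon \le C$, because $w = 2^m$.

Let $y_j$ be the conditional average of $\nu$, given the variables of levels
less than $j$, and let $\Delta_j = y_{j+1} - y_j$.  Then $y_0 = y$,
$y_{m+1} = \nu$ and $|\Delta_j| \le 1$.  We need three properties of
$\Delta_j$.

(i) {\it It is smooth on the scale $\ell_j$.}  If $\nu$ differs at neighboring
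sites $x$ and $x'$, then $v_{m+1}(x)$ is within $\epsilon$ of an integer.  The
values of $Y_{m+1}(x)$ for which this happens form a set of period 1, with
measure at most $2\epsilon$ per period.  Fix all the auxiliary variables
except that of the level $j$ cube containing $x$.  Then $Y_{m+1}(x)$ is
uniform on an interval of length $\delta_j \le 1$, so the event has
conditional probability at most $2\epsilon/\delta_j$.  Since
$|\nabla_b \nu| \le 1 + \epsilon \le C$, we get
$|\nabla_b y_j| \le C \lambda / \ell_j$ for $j \le m$.  Using also
$y_{m+1} = \nu$ and $\ell_m = 1$, we have
$|\nabla_b \Delta_j| \le C\lambda/\ell_j$ for all $j \le m$.

(ii) {\it It vanishes on most cubes.}  If
$\dist(v_j(x), \mathbb{Z}) > 108\, \delta_j$, the remaining levels cannot
change $\nu(x)$, so $\Delta_j(x) = 0$.  Call a level $j$ cube $Q$ active if
$Q^*$ meets the support of $y$ and contains a site at which
$\dist(v_j, \mathbb{Z}) \le 108\, \delta_j$.  This depends only on the levels
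below $j$, and $\rho_Q \Delta_j = 0$ unless $Q$ is active.  By
Eqn.~(\ref{vj}), an active cube has
$\dist(v_j, \mathbb{Z}) \le C \lambda \delta_j$ at a prescribed corner site.
For $j \ge 1$, $v_j$ is uniform modulo 1 at that site, so the probability of
this is at most $C \lambda \delta_j$.  For $j = 0$ that bound is trivial.  The
number $N_j$ of active cubes therefore satisfies
\begin{equation}
 \E_U N_j \le C \lambda\, \delta_j\, (\ell/\ell_j)^3 .
 \label{Nj}
\end{equation}

(iii) {\it Its pieces are centered and locally dependent.}  Fix the random
fields and the levels below $j$.  As a function of the level $j$ variables,
$\xi_Q = \tau(\rho_Q \Delta_j)$ has mean zero.  It depends only on cubes at
most two steps from $Q$.  If we sort the cubes into $5^3$ classes by their
coordinates modulo 5, the $\xi_Q$ within each class are independent.

By (i), $\rho_Q \Delta_j$ is at most $C\lambda$ times an element of
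$\mathcal{T}_{3\ell_j}$, and $3\ell_j \le \ell_0$.  The definition of $a$ then
gives $\|\xi_Q\|_p \le C \lambda a \ell_j$ for almost every value of the
auxiliary variables.  Now we use the Marcinkiewicz-Zygmund
inequality.\cite{MZ37}  For independent centered variables and $p \ge 2$, it
says that the $L^p$ norm of $\sum \xi_Q$ is at most $2\sqrt{p}$ times that of
$(\sum \xi_Q^2)^{1/2}$.  Apply it to each class in (iii), average the $p$th
power over the fields, and use the triangle inequality in $L^{p/2}$.  If
$\E_j$ denotes the average over level $j$ alone, the result is
\begin{equation}
 \left( \E_j \E\, |\tau(\Delta_j)|^p \right)^{1/p}
 \le C (p N_j)^{1/2} \lambda\, a\, \ell_j \, .
\end{equation}
With Jensen's inequality, Eqn.~(\ref{Nj}) and $\delta_j = \ell_j / w$, this
becomes
\begin{equation}
 \E_U \|\tau(\Delta_j)\|_p \le
 C p^{1/2} \lambda^{3/2} a\, \ell\, (\ell/w)^{1/2} .
\end{equation}
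The right side does not depend on $j$, which is special to three dimensions.
There are at most $2\lambda$ levels, $\nu - y = \sum_j \Delta_j$, and
$\ell/w < 2\gamma$.  Thus Eqn.~(\ref{round}) holds on average over the $U_Q$,
and hence for some fixed choice of them.  \hfill $\square$

\medskip\noindent
{\it Proof of Theorem 1.}  We first compare the frozen magnetization before
and after a twist.  Let $f$ vanish outside a cube of side $\ell$, with
$\|f\| = 1$.  For a real function $\alpha$, independent of the fields, set
\begin{equation}
 f^t = f e^{-it\alpha} , \qquad
 g(t) = \langle s(f^t) \rangle_{\theta + t\alpha} \, .
\end{equation}
By tilt symmetry, $\E |g(0)|^2 = D[f]$ and
$\E |g(1)|^2 = D[f e^{-i\alpha}]$.  In the variables of Eqn.~(\ref{Hu}), the
observable in $g(t)$ is $\sum_x f_x e^{i(u_x + \theta_x)}$, which does not
depend on $t$.  So $dg/dt$ is $-\beta$ times the thermal covariance of
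$s(f^t)$ and $I(\alpha)$.  We apply the Schwarz inequality to this covariance,
as in the classical Bogoliubov inequality,\cite{Mer67} and then to the
integral over $t$.  This gives, in every sample,
\begin{equation}
 |g(1) - g(0)|^2 \le V B \, ,
 \label{Bog}
\end{equation}
where, with variances taken at $\theta + t\alpha$,
\begin{equation}
 V = \beta \! \int_0^1 \! \Var\, s(f^t)\, dt \, , \quad
 B = \beta \! \int_0^1 \! \Var\, I(\alpha)\, dt \, .
\end{equation}
Each $f^t$ has the same support and norm as $f$, so
\begin{equation}
 \E V = \int_0^1 X[f^t]\, dt \le \chi_\ell \, .
 \label{EV}
\end{equation}
Integrating Eqn.~(\ref{F2}) gives
\begin{equation}
 0 \le B \le \|\nabla\alpha\|^2 + \tau_\theta(\alpha)
 - \tau_{\theta + \alpha}(\alpha) \, .
 \label{B}
\end{equation}

Next we choose $\alpha$ so that it scrambles the phase of $f$ on a shorter
scale.  Let $N = 216$, and suppose that $\ell \ge N$.  Cut each edge of the
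cube into $N$ intervals of length $q$ or $q + 1$, where
$q = \lfloor \ell/N \rfloor$.  This gives $N^3$ blocks $R$, each contained in
a cube of side $\ell' = \lceil \ell/N \rceil \le 2\ell/N$.  Using the periodic
distance, let $b_R(x) = \max\{0, 1 - \dist(x,R)/q\}$ and
\begin{equation}
 \alpha = 2\pi \sum_R U_R\, b_R \, ,
\end{equation}
with new independent variables $U_R$, uniform on $[0,1]$.

Each $b_R/3$ belongs to $\mathcal{T}_{3q}$, and $3q \le \ell$.  The number of
blocks is an absolute constant.  So Eqns.~(\ref{crude}) and (\ref{B}) and
Theorem~2 give $\|B\|_p \le C p \ell \lambda^5$ for every value of the $U_R$.
Take $p = 3\lambda$.  By Markov's inequality there is a
$B_0 = C \ell \lambda^6$ such that $B > B_0$ has probability at most
$e^{-p} \le \ell^{-3}$.  On that event we use
$|g|^2 \le (\sum_x |f_x|)^2 \le \ell^3$, and otherwise we use
Eqns.~(\ref{Bog}) and (\ref{EV}).  Thus
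$\E |g(1) - g(0)|^2 \le B_0 \chi_\ell + 4$, and
\begin{equation}
 D[f] \le 2 D[f e^{-i\alpha}] + 2 B_0 \chi_\ell + 8 \, .
 \label{step}
\end{equation}

Now average over the $U_R$.  Write $f = \sum_R f_R$, where $f_R$ is the
restriction of $f$ to $R$, and expand $D[f e^{-i\alpha}]$ as a sum over pairs
of blocks.  Call $R'$ adjacent to $R$ if their labels differ by at most one,
modulo $N$, in each direction.  If $R'$ is not one of these 27 blocks, then
$b_R = 1$ on $R$ and $b_R = 0$ on $R'$.  The term for this pair is then
proportional to $e^{\pm 2\pi i U_R}$, with no other dependence on $U_R$, and
it averages to zero.  Each remaining term is bounded in modulus by the mean
of the two corresponding diagonal terms.  Hence
\begin{equation}
 \E_U D[f e^{-i\alpha}] \le 27 \sum_R D_{\ell'} \|f_R\|^2 = 27 D_{\ell'} \, .
\end{equation}
Inserting this in Eqn.~(\ref{step}) and maximizing over $f$,
\begin{equation}
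 D_\ell \le 54\, D_{\ell'} + C \ell \lambda^6 (1 + \chi_\ell) \, .
\end{equation}
Since $54 \ell' \le \ell/2$ and $\chi_{\ell'} \le \chi_\ell$,
Eqn.~(\ref{main}) follows by induction on $\ell$.  The induction starts from
$D_\ell \le \ell^3 \le N^2 \ell$ for $\ell < N$.  \hfill $\square$

\medskip
We now list the consequences.  Taking $\ell = L$ in Theorem~1 gives, for every
$\kk$,
\begin{equation}
 S(\kk) \le C L (\ln L)^6 (1 + \chi_L) + T \chi(\kk) \, .
 \label{Sk}
\end{equation}
At fixed $T$, a bounded susceptibility therefore implies
\begin{equation}
 \left( \E \langle |M|^2 \rangle \right)^{1/2}
 = O\!\left( L^{-1} \ln^3 L \right) .
 \label{M1}
\end{equation}
Conversely, if $\E \langle |M|^2 \rangle \ge c L^{-\mu}$ with $c > 0$ and
$\mu < 2$, then for large $L$
\begin{equation}
 \chi_L \ge c' L^{2 - \mu} / \ln^6 L \, ,
 \label{chilow}
\end{equation}
with $c' > 0$.  The same holds on intermediate scales.  Suppose that
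$\E \langle \cos(\phi_0 - \phi_r) \rangle \ge c (1 + |r|)^{-\mu}$.  Taking $f$
constant on a cube shows that $D_\ell + T\chi_\ell$ is at least of order
$\ell^{3 - \mu}$, so Eqn.~(\ref{chilow}) holds with $\ell$ in place of $L$.
Finally, whenever the exponents in Eqn.~(\ref{exps}) exist,
\begin{equation}
 \bar\eta \ge \eta + 1 \, .
 \label{etas}
\end{equation}

The constant in Theorem~1 is too large to be of use at the sizes which can be
simulated.  There is a variant with a small constant and no logarithms.  Let
$L$ be even, and let $D' = \max_{\kk \ne 0} D(\kk)$.  Then
\begin{equation}
 \E\, |\langle M \rangle| \le \left( \frac{D'}{L^3} \right)^{1/2}
 + \frac{4\pi \sqrt{\chi_L}}{L} \, .
 \label{explicit}
\end{equation}
To see this, take $f = L^{-3/2}$ and $\alpha = 4\pi |x_1| / L$, where
$-L/2 < x_1 \le L/2$ is the first coordinate.  Then $f e^{-i\alpha}$ has no
$\kk = 0$ component, so $\E |g(1)|^2 \le D'$.  The two torques in
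Eqn.~(\ref{B}) have equal averages, so
$\E B \le \|\nabla \alpha\|^2 = 16 \pi^2 L$.  Equations~(\ref{Bog}) and
(\ref{EV}) give $\E |g(1) - g(0)| \le 4\pi (L \chi_L)^{1/2}$, and
$g(0) = L^{3/2} \langle M \rangle$.

Theorem~1 also gives bounds which need no assumption about $\chi$, when it is
combined with the argument of Schwartz and Soffer.  Let
$K = C \ell \lambda^6$ be the prefactor in Eqn.~(\ref{main}), and take
$\|f\| = 1$.  In the Gaussian model, put
$\zeta = \sum_x f_x h_x e^{i\theta_x}$.  Integration by parts gives
$\E [ \bar\zeta \langle s(f) \rangle ] = h_r^2 X[f]$, and
$\E |\zeta|^2 = 2 h_r^2$.  Thus
$h_r^2 \chi_\ell^2 \le 2 D_\ell \le 2K(1 + \chi_\ell)$, and
\begin{equation}
 \chi_\ell \le 1 + 4K/h_r^2 \, , \qquad
 D_\ell \le 2K + 4K^2/h_r^2 \, .
 \label{gauss}
\end{equation}
So in this model $\chi(\kk)$ is at most of order $L$, and $|M|$ at most of
order $L^{-1/2}$, up to logarithms.

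In the fixed-length model we can do the same for the part of the spin which
is perpendicular to its local field, $s^\perp_x = i e^{i\theta_x} \sin u_x$.
The proof of Theorem~1 used only that $s_x$ is $e^{i\theta_x}$ times a
function of $u_x$ of modulus at most one, so it applies to $s^\perp$.  Put
$\zeta = \sum_x f_x e^{i\theta_x}$, so that $\E |\zeta|^2 = 1$.  Integration
by parts in each $\theta_x$, at fixed $\phi$, gives
\begin{equation}
 \E [ \bar\zeta \langle s^\perp(f) \rangle ] = h_r X^\perp[f]
 - \sum_x |f_x|^2\, \E \langle e^{-iu_x} \rangle \, .
\end{equation}
Hence $h_r \chi^\perp_\ell \le 1 + (D^\perp_\ell)^{1/2}$, and Theorem~1 yields
\begin{equation}
 D^\perp_\ell \le 2K (1 + 1/h_r) + K^2/h_r^2 \, .
\end{equation}
We have not obtained such a bound for the parallel part.  For the full spin in
the fixed-length model, the result is Theorem~1 itself.

\section{Discussion}

The absence of ferromagnetism was inferred in Ref.~\onlinecite{Fis18} from the
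saturation of the susceptibility.  Equation~(\ref{chilow}) shows that, at any
temperature where $\chi(\kk)$ is bounded, much more is true.  A ferromagnet
has $\mu = 0$, and needs $\chi_L$ of order at least $L^2$.  A Bragg glass with
$\mu \approx 1.1$ needs about $L^{0.9}$.  Any power-law decay slower than
$r^{-2}$ needs a divergent susceptibility.

The same inequality restricts the magnetization jump.  The jump cannot be
larger than the magnetization of the more strongly magnetized state.  Suppose
that this state has $|M| \ge c L^{-3/4}$, and that it carries a fixed positive
Gibbs weight in a fixed positive fraction of the samples.  Then
Eqn.~(\ref{chilow}) applies with $\mu = 3/2$, and $\chi_L$ must grow at least
like $L^{1/2} / \ln^6 L$.  Thus the exponent $3/4$ is a transient, or the
states are not equilibrium states, or the equilibrium susceptibility is
unbounded.

The published data favor the first possibility.  The warmed samples of
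Ref.~\onlinecite{Fis18} have $|M| = 0.239$, $0.157$ and $0.113$ for $L = 64$,
96 and 128.  The products $L|M|$ are 15.3, 15.1 and 14.5.  These are nearly
constant, as they would be if the power in Eqn.~(\ref{M1}) were attained.  The
data themselves do not conflict with Eqn.~(\ref{explicit}), whose last term is
about $47/L$ if $\chi_L = 14.2$.  The comparison should be made with some
care.  Our results concern the full Gibbs measure with continuous angles, and
the maximum of $\chi$ over $\kk$.  The simulations used discretized angles,
and measured $\chi$ at $\kk = 0$ in states which remembered their history.

The combination $2 + \eta - \bar\eta$ is the exponent which describes the
violation of hyperscaling.  Equation~(\ref{etas}) says that it cannot exceed
$d - 2 = 1$, either in a low temperature phase or at a critical point.  The
continuous symmetry is essential here: at the critical point of the 3D
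random-field Ising model this exponent is close to 1.5.\cite{FM13}  The
elastic theory of the Bragg glass predicts the value $d - 2$.\cite{GL95}  We
therefore expect that the power of $\ell$ in Theorems~1 and 2 cannot be
lowered, but we have not proved this.  We do not expect the powers of the
logarithm to be optimal.

The proofs never used the form of the on-site term in Eqn.~(\ref{Hu}).  Both
theorems therefore hold for $XY$ spins with random anisotropy of any order,
when the axes are uniformly distributed.  They also hold for $n$-component
spins in an isotropic random field, for all $n \ge 2$.  In that case one
writes the first two components of each spin as $r_x e^{i\phi_x}$, and lets
$\theta_x$ be the angle of the field in the same plane.  The bond terms in
Eqn.~(\ref{F2}) acquire factors $r_x r_{x'} \le 1$, and the argument is
otherwise unchanged.  By isotropy, the full $D$ and $\chi$ are both $n/2$
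times their two-component parts.

Some questions remain open.  A logarithmic divergence of $S(k)$ is allowed by
Theorem~1 even when $\chi$ is bounded, so we neither confirm nor exclude it.
Theorem~2 justifies the Imry-Ma estimate of the twist energy as an upper
bound, up to logarithms, but gives no lower bound.  In particular, we have not
shown that there is a phase transition.

\section{Summary}

We have shown that in the 3D RFXYM the disconnected structure factor on a
scale $\ell$ is at most $C \ell (1 + \ln \ell)^6 (1 + \chi_\ell)$, at all
temperatures and field strengths.  This gives $\bar\eta \ge \eta + 1$.  A
bounded susceptibility forces the magnetization per spin to fall at least as
fast as $L^{-1}$, up to logarithms.  It is incompatible with ferromagnetism,
with the predicted Bragg glass, and with an equilibrium magnetization of order
$L^{-3/4}$.  We have also shown that the free energy of a smooth twist is at
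most of order $\ell$ times a power of $\ln \ell$, on both sides of the Imry-Ma
length.

\end{document}
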